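\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\idp}{\mathcal P}
\newcommand{\ida}{\mathfrak a}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\begin{document}

\title{ALGEBRAIC INDEPENDENCE OF VALUES\\ OF NONLINEAR MAHLER FUNCTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
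\maketitle

\begin{abstract}
We prove a theorem of Siegel--Shidlovsky type for nonlinear Mahler systems
$f(z)=R(z,f(z^d))$, whose solutions may be algebraically dependent. Let $t$ be
the transcendence degree of the functions and $\lambda$ the dynamical degree of
the system. If $\lambda^{\sqrt{t+1}}<d$, the values at every regular algebraic
point have transcendence degree $t$, and at all but finitely many of these
points every relation between the values comes from a relation between the
functions. Functions adjoined by solving linear equations do not count in the
condition. In particular, Nishioka's theorem extends to the whole closure of
$\Qb(z)$ under linear Mahler equations. For birational systems of zero entropy
we also treat transcendental points.
\end{abstract}

\section{Introduction}

Fix an integer $d\geq2$ and consider power series
$f=(f_1,\dots,f_n)\in\Qb[[z]]^n$ which satisfy
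\begin{equation}\label{intro_system}
f(z)=R\bigl(z,f(z^d)\bigr),\qquad R\in\Qb(z,X_1,\dots,X_n)^n .
\end{equation}
Write $t=\trdeg_{\Qb(z)}\Qb(z,f)$. The basic problem of Mahler's method is to
prove, for algebraic $\alpha$ with $0<|\alpha|<1$, that
\begin{equation}\label{intro_goal}
\trdeg_{\Q}\Q\bigl(f_1(\alpha),\dots,f_n(\alpha)\bigr)=t .
\end{equation}
The model is the Siegel--Shidlovsky theorem on $E$-functions, together with its
refinement by Nesterenko and Shidlovsky~\cite{NS}: outside a finite set of
points, the relations between the values are specializations of relations
between the functions.

For \emph{linear} systems the problem is solved. Equality~\eqref{intro_goal} at
regular points is Nishioka's theorem~\cite{Ni90}, and the lifting of relations
is due to Philippon~\cite{Ph15} and to Adamczewski and Faverjon~\cite{AF17}.
The recent advances on several variables and on measures
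\cite{AFann,AF26,Br} also concern linear systems.

Much less is known for \emph{nonlinear} systems, although they are as old as the
method. Mahler~\cite{Ma} and Nishioka~\cite{Ni82} proved the transcendence of
values of a single function, under conditions on degrees. T\"opfer~\cite{To95}
and Greuel~\cite{Gr} bounded the left-hand side of~\eqref{intro_goal} from below
for algebraically independent functions, their equations being solved for
$f(z^d)$ or implicit. These bounds reach $n$ only when $d$ is large in terms of
both $n$ and the degree $\ell$ of the equations. The zero estimates of Nishioka
and T\"opfer (see \cite[Chapter~4]{Ni96} and \cite{To98}) already require
$\ell^{\,n}<d$. Zorin~\cite{Zo12} developed multiplicity estimates for
algebraically dependent functions. For nonlinear systems his estimate depends on
a hypothesis about stable varieties, and the applications to values
in~\cite{Zo13} are to linear systems.

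We measure nonlinearity by the growth of degrees under iteration.
Iterating~\eqref{intro_system} gives $f(z)=R_k(z,f(z^{d^k}))$, and the
\emph{dynamical degree} is $\lambda=\lim_k(\deg_XR_k)^{1/k}$. It is at most
$\deg_XR$, and it equals $1$ for linear systems. We shall see that $f$ is always
meromorphic in the unit disc. Regular points are introduced in
Definition~\ref{def_regular}. They include every $\alpha$ such that $R$ is
defined, with non-zero Jacobian in $X$, at all the points
$(\alpha^{d^k},f(\alpha^{d^{k+1}}))$. The non-regular points have no
accumulation point in the open unit disc.

\begin{theorem}[Principal result, simplified version]\label{intro_main}
Assume that
\[
\lambda^{\sqrt{t+1}}<d .
\]
Then~\eqref{intro_goal} holds at every regular algebraic point $\alpha$. For all
but finitely many of these points, every $Q\in\Qb[X]$ with $Q(f(\alpha))=0$ has
the form $Q(X)=P(\alpha,X)$, where $P\in\Qb[z,X]$ and $P(z,f(z))=0$.
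\end{theorem}

The full statement, Theorem~\ref{main}, counts only the nonlinear part of the
system. Once a system satisfies the condition, one may adjoin any number of
derivatives and of solutions of linear Mahler equations, with coefficients in
the field already constructed, and the conclusion persists. Starting from
$\Qb(z)$, this gives Nishioka's theorem for every $d\geq2$ in a field closed
under solving linear Mahler equations (Theorem~\ref{closure}). As a nonlinear
example, the numbers
\[
\alpha+\Bigl(\alpha^3+\bigl(\alpha^9+(\alpha^{27}+\cdots)^2\bigr)^2\Bigr)^2
\qquad\text{and}\qquad \alpha+\alpha^3+\alpha^9+\alpha^{27}+\cdots
\]
are algebraically independent for every algebraic $\alpha$ with $0<|\alpha|<1$.

For birational systems with $\lambda=1$ we prove in Theorem~\ref{complex} that
$\trdeg_\Q\Q(\alpha,f(\alpha))\geq t$ at every regular \emph{complex} point.
For linear systems, transcendental points were studied in~\cite{Am,Ph98,Zo13};
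the bound of~\cite{Zo13}, which allows dependent functions, is $t-1$.

We do not settle the problem for all systems. The degree condition is essential
to our proof, and we do not know whether~\eqref{intro_goal} can fail without it.

Here is the plan of the proof. A relation at $\alpha$ is carried by the
functional equation to the point $\alpha^\eta$, where $\eta=d^k$. There it has
degree about $\eta^\rho$, with $\rho=\log\lambda/\log d$, and very large
coefficients. The box principle turns it into an integer polynomial $P$ of
comparable degree and with \emph{small} coefficients, such that $P(z,f(z))$ is a
non-zero function vanishing at $\alpha^\eta$. Near the unit circle, at every
place, $f$ is a quotient of functions of order of growth about $\rho$. Jensen's
formula and the product formula then forbid a zero so close to the origin,
provided the order of $P(z,f)$ at $0$ is well controlled. The control comes from
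an unconditional multiplicity estimate, Theorem~\ref{mult}. The exponent $\rho$
enters once through the degree and once through the growth, which explains the
condition $(t+1)\rho^2<1$. No criterion for algebraic independence is used.

Several ideas are borrowed. Working at a radius close to $1$ comes from the
proof of the Mahler--Manin conjecture~\cite{BDGP}, from Nesterenko~\cite{Ne} and
from Philippon's $K$-functions~\cite{Ph98}. The multiplicity estimate follows the
scheme of~\cite{Ne} and~\cite{Zo12}: a transference lemma, a polynomial of
minimal degree, and a bound for a number of components. In place of Philippon's
transference lemma, used in~\cite{Zo12}, we give a short argument with Kleiman's
theorem, in the spirit of the Seshadri constant methods of~\cite{FN}.

\section{Framework, definitions and first properties}

\subsection{General framework}

We write $\sigma u(z)=u(z^d)$, and $\ord$ for the order at $z=0$. The letter $c$
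denotes positive constants which may change from line to line. We use two groups
of variables, $X=(X_1,\dots,X_a)$ and $Y=(Y_1,\dots,Y_b)$, either of which may
be empty. Put $U=(X,Y)$ and $n=a+b$. Let $f=(g,h)\in\Qb[[z]]^n$ satisfy
\begin{equation}\label{system}
g=R(z,\sigma g),\qquad h=S(z,\sigma g,\sigma h).
\end{equation}
Here $R_i=A_i/A_0$ and $S_j=B_j/B_0$, with $A_i\in\Qb[z,X]$ and
$B_j\in\Qb[z,X,Y]$, are written over their least common denominators, and
$A_0B_0$ does not vanish at $(z,\sigma f)$.

Put $\Phi=\Phi_1=(R,S)$ and $\Phi_{k+1}(z,U)=\Phi_k(z,\Phi(z^{d^k},U))$. Then
$f=\Phi_k(z,\sigma^kf)$ is a system of the same kind, with $d^k$ in place of $d$.

\begin{definition}
Put $\deg_1\Phi=\max_i(1,\deg_XA_i)$ and $\deg_2\Phi=\max_j(1,\deg_YB_j)$. Both
are submultiplicative under iteration, so we may define
\[
\mu=\lim_{k\to\infty}(\deg_2\Phi_k)^{1/k},\qquad
\lambda=\max\Bigl(\mu,\ \lim_{k\to\infty}(\deg_1\Phi_k)^{1/k}\Bigr).
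\]
We also put $s=\trdeg_{\Qb(z)}\Qb(z,g)$, $t=\trdeg_{\Qb(z)}\Qb(z,f)$ and
$m=t+1$.
\end{definition}

We number the functions so that $g_1,\dots,g_s,h_1,\dots,h_{t-s}$ are
algebraically independent over $\Qb(z)$, and denote the corresponding $t$
variables by $W$. Let $\idp\subset\Qb[z,U]$ be the prime ideal of polynomials
vanishing at $(z,f)$, and $\X$ its zero locus, of dimension $m$. The fibre of
$\X$ over $z=\beta$ is $\X_\beta$. For algebraic $\beta$ we put
$\idp_\beta=\{P(\beta,U):P\in\idp\}$.

\begin{lemma}\label{Delta}
Let $\pi(z,U)=(z^d,U)$ and $\Psi(z,U)=(z,\Phi(z,U))$. There is a polynomial
$\Delta$, divisible by $A_0B_0$ and with $\Delta(z,\sigma f)\neq0$, such that
$\Psi$ maps $\pi^{-1}(\X)\cap\{\Delta\ne0\}$ into $\X$ with finite fibres.
\end{lemma}
\begin{proof}
A polynomial $\sum_{0\le j<d}z^jP_j(z^d,U)$ vanishes at $(z,\sigma f)$ if and
only if all $P_j$ lie in $\idp$. Hence $\pi^{-1}(\X)$ is irreducible of
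dimension $m$, with generic point $(z,\sigma f)$. The map $\Psi$ sends this
point to the generic point $(z,f)$ of $\X$, so it is generically finite.
\end{proof}

For linear systems the next fact is proved in~\cite{AF17}.

\begin{lemma}\label{prime}
For all but finitely many $\beta\in\Qb$, the ideal $\idp_\beta$ is prime of
dimension $t$.
\end{lemma}
\begin{proof}
By~\cite[9.7.7]{EGA} it suffices to show that $\Qb(z)$ is algebraically closed
in $F=\Qb(z,f)$. Let $F_0$ be its algebraic closure in $F$, of finite degree
$e$. By~\eqref{system}, any $u\in F_0$ can be written as
$\sum_{0\le j<d}z^j\sigma u_j$ with $u_j\in F$. Each term is a linear
combination of the series $u(\zeta z)$ with $\zeta^d=1$, so it is algebraic, and
$u_j\in F_0$. Thus $F_0\subset(\sigma F_0)(z)$. Both fields have degree $e$ over
$\Qb(z)$, so they are equal. The finite set of branch points of $F_0$ in
$\Qb^{\,*}$ therefore equals its own preimage under $z\mapsto z^d$, and must be
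empty. So $F_0$ is generated by an $e$-th root of $z$. Since
$F_0\subset\Qb((z))$, we get $e=1$.
\end{proof}

\subsection{Analytic and arithmetic properties}\label{ss_analytic}

We call the system \emph{normalized} if $A_0\equiv B_0\equiv1$ and
$A_i\equiv B_j\equiv0$ modulo $z$ for all $i,j\geq1$. In that case $f(0)=0$.

Every system can be normalized. Let $p$ be the Taylor polynomial of $f$ of a
large degree $J$, and write $f=p+z^J\tilde f$. Then $\tilde f$ satisfies the
system given by $z^{-J}\bigl(\Phi(z,\sigma p+z^{dJ}U)-p\bigr)$. Let
$\kappa z^{e}$ be the first term of $A_0(z,\sigma g)$, and suppose $dJ>e+J$.
After the substitution, $A_0$ and $A_i-p_iA_0$ are congruent modulo $z^{dJ}$ to
$A_0(z,\sigma g)$ and $A_0(z,\sigma g)(g_i-p_i)$. It remains to divide them by
$\kappa z^e$ and $\kappa z^{e+J}$, and to treat $S$ in the same way. This change
of variables is affine in $U$, is invertible for $z\neq0$, and preserves
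$\deg_1$ and $\deg_2$.

Let the system be normalized. Fix integers $\ell>\ell'\geq2$ with
$\ell\geq\deg_1\Phi$ and $\ell'\geq\deg_2\Phi$, and put
\[
\rho=\frac{\log\ell}{\log d},\qquad \rho'=\frac{\log\ell'}{\log d}.
\]
With new variables $X_0,Y_0$, we also regard $A=(A_0,\dots,A_a)$ as forms of
degree $\ell$, and $B=(B_0,\dots,B_b)$ as forms of some bi-degree
$(\ell'',\ell')$. Let $\kk\subset\C$ be a number field containing their
coefficients. Let $\Sigma$ be a finite set of places of $\kk$, containing the
archimedean ones, outside which these coefficients are integral. For
$u=\sum u_jz^j$ put $\|u\|_{v,r}=\sum|u_j|_vr^j$. This norm is
submultiplicative. For vectors we take the maximum over the coordinates.

\begin{lemma}\label{growth}
There are vectors $G=(G_0,\dots,G_a)$ and $H=(H_0,\dots,H_b)$ of series in
$\kk[[z]]$, integral outside $\Sigma$, such that $G_0(0)=H_0(0)=1$,
$g_i=G_i/G_0$, $h_j=H_j/H_0$ and
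\begin{equation}\label{lift}
G=A(z,\sigma G),\qquad H=B(z,\sigma G,\sigma H).
\end{equation}
For $v\in\Sigma$ and $0<r<1$ they satisfy
$\log\|(G,H)\|_{v,r}\leq c(1-r)^{-\rho}$.
\end{lemma}
\begin{proof}
Iterate the right-hand side of~\eqref{lift}, starting from the constant vector
$o=((1,0,\dots,0),(1,0,\dots,0))$. The iterates have constant term $o$ and
converge $z$-adically to a solution which is integral outside $\Sigma$. A
normalized system has only one power series solution, so the quotients are $g$
and $h$.

If $u(0)=o$ and $\|u-o\|_{v,r}\leq1$, then $\|\sigma u-o\|_{v,r}\leq r$, so the
next iterate is within $cr$ of $o$. Hence $\|(G,H)\|_{v,r_*}$ is finite for some
$r_*\in(0,1)$. Put $r_k=r_*^{1/d^k}$, $x_k=\log\|G\|_{v,r_k}$ and
$y_k=\log\|H\|_{v,r_k}$. By~\eqref{lift},
\[
x_{k+1}\leq\ell x_k+c,\qquad y_{k+1}\leq\ell'y_k+\ell''x_k+c .
\]
So $x_k,y_k\leq c\,\ell^k=c\,d^{k\rho}$. The bound follows, as
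$1-r_k\asymp d^{-k}$.
\end{proof}

In particular, every solution of~\eqref{system}, normalized or not, is
meromorphic in the unit disc. From now on $\alpha_k$ stands for $\alpha^{d^k}$.

\begin{definition}\label{def_regular}
A complex number $\alpha$ with $0<|\alpha|<1$ is \emph{regular} if, for every
$k\geq0$, the function $f$ is holomorphic at $\alpha_{k+1}$, the polynomial
$A_0B_0$ does not vanish at $(\alpha_k,f(\alpha_{k+1}))$, and
$u=f(\alpha_{k+1})$ is an isolated solution in $\X_{\alpha_{k+1}}$ of the
equation $\Phi(\alpha_k,u)=f(\alpha_k)$.
\end{definition}

\begin{remark}\label{rem_regular}
By Lemma~\ref{Delta}, $\alpha$ is regular unless some $\alpha_k$ is a pole of
$\sigma f$ or a zero of $\Delta(z,\sigma f)$. Each disc $|z|\leq r<1$ thus
contains only finitely many non-regular points. If $\alpha$ is regular, each of
$f(\alpha_k)$ and $f(\alpha_{k+1})$ is algebraic over the field generated by
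$\alpha$ and the other one. Hence $\trdeg_\Q\Q(\alpha_k,f(\alpha_k))$ does not
depend on $k$.
\end{remark}

\subsection{Bi-degrees}

A \emph{bi-degree} is a pair of integers $L=(N,N')$ with $N\geq N'\geq1$. Let
$\A(L)$ be the space of polynomials in $\Qb[z,U]$ of degree at most $N$ in
$(z,X)$ and at most $N'$ in $Y$, and put
\[
V(L)=N^{s+1}N'^{\,t-s}.
\]
We identify $L$ with the very ample bundle $\mathcal O(N,N')$ on
$\mathbb P^{a+1}\times\mathbb P^b$. Subvarieties $Z\subset\X$ are irreducible and
defined over $\Qb$, and $\deg_LZ$ is the degree of the closure of $Z$ in the
embedding given by $L$.

\begin{lemma}\label{degrees}
\begin{enumerate}
\item[a)] $\deg_L\X\leq cV(L)$.
\item[b)] If no element of $\A(L)\setminus\idp$ vanishes on $Z$, then
$\deg_LZ\geq V(L)/(m+1)!$.
\item[c)] Let $K\geq1$ be an integer. The components $Z$ of the zero locus in
$\X$ of any subset of $\A(KL)$ satisfy $\sum_Z\deg_LZ\leq K^m\deg_L\X$.
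\end{enumerate}
\end{lemma}
\begin{proof}
The image of $\X$ in $\mathbb P^{a+1}$ has dimension $s+1$. So $\deg_L\X$ is a
fixed linear combination of the $N^jN'^{\,m-j}$ with $j\leq s+1$, which gives a).
In b), the monomials in $z$ and $W$ show that the restriction of $\A(L)$ to $Z$
has dimension at least $V(L)/m!$. This dimension is at most $\deg_LZ+\dim Z$,
because the degree of a projective variety exceeds its codimension in its linear
span. Finally, c) follows from B\'ezout's inequality for a linear section in the
embedding given by $KL$, see~\cite[Example~12.3.1]{Fu}.
\end{proof}

\section{Transference lemma and multiplicity estimate}

In this section the system is normalized. A \emph{Puiseux point} of $Z\subset\X$
is a vector $y$ of Puiseux series over $\Qb$ such that $(z,y)$ satisfies the
equations of $Z$.

\begin{lemma}[Transference lemma]\label{transference}
For every integer $K\geq1$ there is a constant $c(K)$ with the following
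property. For every bi-degree $L$ there are a number $\tau$ with
$K^2<\tau\leq c(K)V(L)$ and a Puiseux point $y$ of $\X$ with
$\ord(y-f)\geq\tau$, such that
\begin{equation}\label{rigid}
P\in\A(KL),\quad \ord P(z,f)\geq\tau/K\qquad\Longrightarrow\qquad P(z,y)=0 .
\end{equation}
\end{lemma}
\begin{proof}
For an integer $T$ let $f^{<T}$ be the truncation of $f$ modulo $z^T$, and let
$\ida=(z^T,\,U-f^{<T}(z))\subset\Qb[\X]$. This ideal is supported at the origin.
We first show that its Samuel multiplicity satisfies
\begin{equation}\label{samuel}
e(\ida)\geq T/2^m\qquad\text{for all large }T .
\end{equation}
For each variable $U_j$ outside $W$, let $M_j(z,W,U_j)\in\idp$ be its minimal
equation. Then $\partial M_j/\partial U_j\notin\idp$. By the Jacobian criterion
there is $M\notin\idp$ such that $M\idp$ lies in the ideal generated by the
$M_j$. Let $c_0$ bound the orders of $M$ and of the $\partial M_j/\partial U_j$
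at $(z,f)$, and let $T>2c_0$. Send each variable $U_i$ of $W$ to $f_i+z^Tu_i$,
where the $u_i$ are $t$ indeterminates. Hensel's lemma in $\Qb[u][[z]]$ gives
roots of the $M_j$ congruent to $f_j$ modulo $z^{T-c_0}$. The image of $M$ is
non-zero, so we obtain a homomorphism $\Qb[\X]\to\Qb[u][[z]]$. It maps $\ida^k$
into $(z^{k(T-c_0)})$. The products
\[
z^{j_0}\prod_{U_i\in W}(U_i-f_i^{<T})^{j_i},\qquad
j_0+T\sum j_i<k(T-c_0),
\]
have linearly independent images modulo $z^{k(T-c_0)}$, as their first terms
show. Their number is asymptotic to $k^m(T-c_0)^m/(m!\,T^t)$. This
proves~\eqref{samuel}.

Take $T=c(K)V(L)$, with $c(K)$ a large integer. By~\eqref{samuel} and
Lemma~\ref{degrees}~a), we have $e(\ida)>K^{2m}\deg_L\X$. Blow up $\ida$ in the
projective closure of $\X$, and let $E$ be the exceptional divisor.
By~\cite[\S4.3]{Fu},
\[
(K^2L-E)^m=K^{2m}\deg_L\X-e(\ida)<0 .
\]
By Kleiman's theorem~\cite[Theorem~1.4.9]{La}, the class $K^2L-E$ has negative
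degree on some irreducible curve. That curve is not contained in $E$, on which
$-E$ is ample. Its image is a curve $C\subset\X$ with
\begin{equation}\label{curve}
\sum_xv_x(\ida)>K^2\deg_LC ,
\end{equation}
where $x$ runs over the branches of $C$ at the origin and $v_x$ is the order on
the branch.

A coordinate which does not vanish identically on $C$ has at most $\deg_LC$
zeros on it. So $z$ does not vanish identically on $C$, since otherwise $\ida$
would restrict to $(U)$, contradicting~\eqref{curve}. Put
$\tau=\max_xv_x(\ida)/v_x(z)$. Then $\tau\leq T$, and $\tau>K^2$
by~\eqref{curve}. A branch attaining the maximum gives the Puiseux point $y$.
If $P$ is as in~\eqref{rigid}, then
\[
v_x(P)\geq\min\bigl(v_x(\ida),\,v_x(z)\ord P(z,f)\bigr)\geq v_x(\ida)/K
\]
for every $x$. By~\eqref{curve}, $P$ has more than $K\deg_LC$ zeros on $C$, so
it vanishes on $C$.
\end{proof}

We now bring in the functional equation. For $P\in\A(L)$, with $L=(N,N')$,
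define $P_0,\dots,P_{d-1}$ by
\begin{equation}\label{cartier}
A_0^NB_0^{N'}\,P\bigl(z,\Phi(z,U)\bigr)=\sum_{j=0}^{d-1}z^jP_j(z^d,U).
\end{equation}
Since $N\geq N'$ and $R$ does not involve $Y$, we have $P_j\in\A(c_1L)$ for a
fixed integer $c_1$. Substituting $U=\sigma f$ and separating exponents modulo
$d$ gives
\begin{equation}\label{cartier_ord}
\ord P_j(z,f)\geq\tfrac1d\ord P(z,f)-1 .
\end{equation}

For a subvariety $Z$, let $\omega(Z)$ be the supremum of $\ord(y-f)$ over its
Puiseux points. Every polynomial $P$ vanishing on $Z$ satisfies
$\ord P(z,f)\geq\omega(Z)$. In particular $\omega(Z)<\infty$ if $Z\neq\X$.

\begin{lemma}\label{push}
There is a constant $c_2$ with the following property. To each subvariety
$Z\neq\X$ with $\omega(Z)>c_2$ one can attach a subvariety $Z^+$ of the same
dimension, with $\omega(Z^+)>\omega(Z)$, such that $P$ vanishes on $Z^+$
whenever $P_0,\dots,P_{d-1}$ vanish on $Z$.
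\end{lemma}
\begin{proof}
Take $c_2=1+\ord\Delta(z,\sigma f)$, with $\Delta$ as in Lemma~\ref{Delta}.
Choose a Puiseux point $y$ of $Z$ with $\ord(y-f)>\max(c_2,\omega(Z)/2)$. Let
$Z'$ be a component of $\pi^{-1}(Z)$ containing $(z,\sigma y)$. It has the
dimension of $Z$, because $\pi$ is finite and flat. Since
$\Delta(z,\sigma y)\neq0$, the closure $Z^+$ of $\Psi(Z'\cap\{\Delta\neq0\})$
has that dimension too. It contains the Puiseux point $\Phi(z,\sigma y)$. As the
system is normalized,
\[
\ord\bigl(\Phi(z,\sigma y)-f\bigr)\geq d\,\ord(y-f)>\omega(Z).
\]
The last assertion follows from~\eqref{cartier}.
\end{proof}

\begin{theorem}[Multiplicity estimate]\label{mult}
There is a constant $c$ such that, for every bi-degree $L$ and every
$P\in\A(L)\setminus\idp$,
\[
\ord P(z,f)\leq cV(L).
\]
\end{theorem}
\begin{proof}
Let $c_3$ be an integer with $c_3\geq\max(c_1,c_2,2d)$. Let $\kappa$ be an
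integer such that $2^m(m+1)!\deg_L\X\leq\kappa V(L)$ for all $L$. Define
\[
i_0=0,\qquad i_{r+1}=i_r+\kappa c_3^{\,mi_r},\qquad K=c_3^{\,i_m}.
\]
Suppose that $\ord P(z,f)\geq c(K)V(L)$, where $L=(N,N')$. Take $\tau$ and $y$
from Lemma~\ref{transference}. Then $P(z,y)=0$. Put $L_j=(j,\min(j,N'))$ for
$1\leq j\leq N$. Let $\nu$ be the least index such that some element of
$\A(L_\nu)\setminus\idp$ vanishes at $(z,y)$. This element has order at least
$\tau$ at $(z,f)$.

Call a subvariety $Z$ \emph{near} if $\omega(Z)\geq\tau$. Every near subvariety
satisfies
\begin{equation}\label{near}
\deg_{L_\nu}Z\geq\frac{V(L_\nu)}{2^m(m+1)!}\geq\frac{\deg_{L_\nu}\X}{\kappa}.
\end{equation}
This is clear for $\nu=1$. For $\nu>1$, an element of
$\A(L_{\nu-1})\setminus\idp$ vanishing on $Z$ would have order at least $\tau$.
By~\eqref{rigid} it would vanish at $(z,y)$, against the choice of $\nu$. So
Lemma~\ref{degrees}~b) applies to $L_{\nu-1}$ and gives~\eqref{near}.

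For $0\leq i\leq i_m$, let $\B_i$ be the zero locus in $\X$ of
\[
\mathcal I_i=\bigl\{Q\in\A(c_3^{\,i}L_\nu):\ \ord Q(z,f)\geq\tau/c_3^{\,i}\bigr\}.
\]
These loci decrease. We have $\B_0\neq\X$, and $(z,y)\in\B_{i_m}$
by~\eqref{rigid}. So each $\B_i$ has a near component. By~\eqref{near} and
Lemma~\ref{degrees}~c), it has at most $\kappa c_3^{\,mi}$ of them. Let $n_i<m$
be their largest dimension; the sequence $n_i$ is non-increasing.

If $i<i_m$ and $Q\in\mathcal I_i$, then all $Q_j$ lie in $\mathcal I_{i+1}$,
by~\eqref{cartier_ord} and $\tau>K$. Hence for a near subvariety
$Z\subset\B_{i+1}$, the subvariety $Z^+$ is near and lies in $\B_i$.

Suppose that $n_{i_{r+1}}=n_{i_r}$ for some $r<m$. Take a near component $Z_0$
of $\B_{i_{r+1}}$ of this dimension, and put $Z_{j+1}=Z_j^+$. For
$0\leq j\leq i_{r+1}-i_r$, the variety $Z_j$ is near, lies in $\B_{i_r}$ and has
dimension $n_{i_r}$. It is therefore a near component of $\B_{i_r}$. The $Z_j$
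are distinct, since $\omega(Z_j)$ is strictly increasing. This gives
$\kappa c_3^{\,mi_r}+1$ near components, which is too many. So
$m>n_{i_0}>n_{i_1}>\dots>n_{i_m}\geq0$, a contradiction.
\end{proof}

\section{Principal result}

\begin{theorem}\label{main}
Let $f$ be a solution of~\eqref{system}, and assume that
\begin{equation}\label{condition}
\log\lambda\cdot\bigl((s+1)\log\lambda+(t-s)\log\mu\bigr)<(\log d)^2 .
\end{equation}
Then $\trdeg_\Q\Q(f(\alpha))=t$ for every regular algebraic point $\alpha$. For
all but finitely many of these points, $\idp_\alpha$ is the ideal of all
algebraic relations over $\Qb$ between the coordinates of $f(\alpha)$.
\end{theorem}

\begin{remark}
For $b=0$ this is Theorem~\ref{intro_main}. If $\mu=1$,
condition~\eqref{condition} reads $\lambda^{\sqrt{s+1}}<d$, whatever the value
of $t$.
\end{remark}

We deduce the theorem from a proposition and two lemmas. In all three the system
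is normalized, and the notation is that of subsection~\ref{ss_analytic}.

\begin{proposition}\label{gap}
Let $L=(N,N')$, and let $P\in\A(L)\setminus\idp$ have integer coefficients of
absolute value at most $e^\theta$. Let $\beta\in\C$ satisfy $0<|\beta|<1/2$,
$G_0(\beta)H_0(\beta)\neq0$ and $P(\beta,f(\beta))=0$. Then
\[
\log\frac1{|\beta|}\leq c\,\theta+c\,\bigl(N\,V(L)^\rho\bigr)^{1/(1+\rho)},
\]
where $c$ does not depend on $L$, $P$, $\theta$ or $\beta$.
\end{proposition}
\begin{proof}
Write $V=V(L)$. The series $\varphi=G_0^NH_0^{N'}P(z,f)$ is a polynomial in
$z,G,H$, of degree at most $2N$ in $(G,H)$. Its coefficients are integral
outside $\Sigma$. Let $\gamma z^M$ be its first non-zero term. By
Theorem~\ref{mult}, $M\leq cV$. Choose
\[
r=1-\tfrac12(N/V)^{1/(1+\rho)}\in[\tfrac12,1).
\]
For $v\in\Sigma$, Lemma~\ref{growth} gives
\[
\log|\gamma|_v\leq\log\bigl(r^{-M}\|\varphi\|_{v,r}\bigr)
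\leq\theta+cN(1-r)^{-\rho}+cV(1-r)\leq\Theta ,
\]
where $\Theta=\theta+c(NV^\rho)^{1/(1+\rho)}$. At the place given by
$\kk\subset\C$, the function $z^{-M}\varphi$ is holomorphic in the unit disc and
vanishes at $\beta$. There Jensen's formula improves the bound to
$\log|\gamma|\leq\Theta+\log(2|\beta|)$. The product formula for $\gamma$ now
yields $\log(1/2|\beta|)\leq c\,\Theta$.
\end{proof}

\begin{lemma}\label{transport}
There is $r_0\in(0,1/2)$ such that $G_0H_0$ has no zero in $|z|<r_0$ and the
following holds. Let $\alpha$ be algebraic with $0<|\alpha|<r_0$, and suppose
that $Q(f(\alpha))=0$ for some $Q\in\Qb[U]\setminus\idp_\alpha$. Then for every
$k$ there is a non-zero $\Gamma_k\in\Z[W]$ which vanishes at $f(\alpha_k)$ and
satisfies
\[
\deg_X\Gamma_k\leq c\,\ell^k,\qquad \deg_Y\Gamma_k\leq c\,\ell'^{\,k},\qquad
\log\|\Gamma_k\|\leq c\,\ell^kd^k .
\]
Here $\|\cdot\|$ is the sum of the absolute values of the coefficients, and $c$
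does not depend on $k$.
\end{lemma}
\begin{proof}
Multiply a basis of $\Qb(z,g)$ over $\Qb(z,g_1,\dots,g_s)$ by a basis of
$\Qb(z,f)$ over $\Qb(z,g,h_1,\dots,h_{t-s})$. This gives a basis of the function
field of $\X$ over $\Qb(z,W)$. In it, multiplication by the $X_i$ is given by
matrices whose entries do not involve $Y$; let $D_1\in\Qb[z,X_1,\dots,X_s]$ be a
common denominator. Let $D_2\in\Qb[z,W]$ be a common denominator for the
matrices of the $Y_j$. Choose a non-zero multiple $D\in\Qb[z,W]$ of $D_1D_2$
such that $\Qb[\X][1/D]$ is free over $\Qb[z,W][1/D]$ on our basis.

Take $r_0$ so small that the punctured disc $0<|z|<r_0$ contains no zero of
$G_0H_0$, of $D(z,f)$ or of $\Delta(z,\sigma f)$, and no exceptional point of
Lemma~\ref{prime}.

Let $Q_0$ be the bi-homogenization of $Q$, and put
\[
Q_{k+1}(z,X,Y)=Q_k\bigl(z,A(z^{d^k},X),B(z^{d^k},X,Y)\bigr).
\]
The bi-degrees $(p_k,q_k)$ of these forms satisfy $q_{k+1}=\ell'q_k$ and
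$p_{k+1}=\ell p_k+\ell''q_k$. Hence $p_k\leq c\ell^k$ and
$q_k\leq c\ell'^{\,k}$. Let $\bar Q_k(U)$ be $Q_k$ at $z=\alpha$, $X_0=Y_0=1$.
By~\eqref{lift}, $\bar Q_k$ vanishes at $f(\alpha_k)$.

The fibres $\X_{\alpha_k}$ are irreducible of dimension $t$. By
Lemma~\ref{Delta}, the map $\Phi(\alpha_k,\cdot)$ from $\X_{\alpha_{k+1}}$ to
$\X_{\alpha_k}$ has finite fibres on a non-empty open set, so it is dominant.
By induction, $\bar Q_k\notin\idp_{\alpha_k}$.

The ring $(\Qb[U]/\idp_{\alpha_k})[1/D(\alpha_k,W)]$ is a domain, free of finite
rank over $\Qb[W][1/D(\alpha_k,W)]$. So the norm of $\bar Q_k$ is non-zero. It
is a multiple of $\bar Q_k$ in this ring, and therefore vanishes at
$f(\alpha_k)$. The same is true of the norm $\Gamma'_k$ of
$D_1(\alpha_k,W)^{p_k}D_2(\alpha_k,W)^{q_k}\bar Q_k$. This norm is a determinant
of fixed size whose entries are polynomials in $W$, and it has the required
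degrees.

It remains to bound the coefficients. Take a Galois number field containing
$\alpha$ and the coefficients of $Q$, $A$, $B$, $D_1$, $D_2$ and the matrices.
All our polynomials are integral outside a fixed finite set of places. At a
place $v$ of this set, passing from $Q_k$ to $Q_{k+1}$ raises $\log\|\cdot\|_v$
by at most $c\ell^k$ and the degree in $z$ by at most $c\ell^kd^k$. Thus
$\log\|\bar Q_k\|_v\leq c\ell^kd^k$. At $z=\alpha_k$, the polynomials $D_1,D_2$
and the numerators of the matrices have $\log\|\cdot\|_v\leq cd^k$. Hence
$\log\|\Gamma'_k\|_v\leq c\ell^kd^k$. We obtain $\Gamma_k$ by multiplying the
conjugates of $\Gamma_k'$ and clearing denominators.
\end{proof}

\begin{lemma}\label{box}
In the situation of Lemma~\ref{transport}, there is a constant $c$ such that for
every large integer $\Lambda$ and every $k$ there is a non-zero $P\in\Z[z,W]$
with $P(\alpha_k,f(\alpha_k))=0$ and
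\[
\deg_{z,X}P\leq c\Lambda\ell^k,\qquad\deg_YP\leq c\Lambda\ell'^{\,k},
\]
whose coefficients have absolute value at most $\exp(cd^k/\Lambda)$.
\end{lemma}
\begin{proof}
Put $\eta=d^k$, $E=c_4\ell^k$ and $E'=c_4\ell'^{\,k}$, where the integer $c_4$
exceeds the constant of Lemma~\ref{transport}. Put $N=\Lambda E$ and
$N'=\Lambda E'$. There are $\mathcal D=N^sN'^{\,t-s}$ monomials in $W$ of
degree $<N$ in each $X_i$ and $<N'$ in each $Y_j$. Let $P$ run over the
combinations of their products with $1,z,\dots,z^{N-1}$, with integer
coefficients in $[0,e^\theta]$, where $0<\theta\leq\eta$.

Let $\omega_1,\dots,\omega_\delta$ be an integral basis of $\Q(\alpha)$, and $q$
a denominator of $\alpha$. Then
\[
q^{N\eta}P(\alpha_k,W)=\sum_{i=1}^\delta\omega_iP^{(i)}(W),
\]
where the $P^{(i)}$ have integer coefficients bounded by
$\Omega=\lceil e^{cN\eta}\rceil$. Let $\Pi_1,\dots,\Pi_\delta\in\Z[W]$ run over
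the polynomials of degree $<N-E$ in each $X_i$ and $<N'-E'$ in each $Y_j$, with
coefficients in $[0,\Omega]$. Each of them has
$\mathcal D(1-1/\Lambda)^t\geq\mathcal D(1-t/\Lambda)$ coefficients. Consider
the linear map
\[
(P,\Pi_1,\dots,\Pi_\delta)\longmapsto
\bigl(P^{(i)}-\Gamma_k\Pi_i\bigr)_{1\leq i\leq\delta}.
\]
It is applied to at least
$e^{\theta N\mathcal D}\,\Omega^{\delta\mathcal D(1-t/\Lambda)}$ tuples, and it
takes at most $(5\Omega\|\Gamma_k\|)^{\delta\mathcal D}$ values on them. Two
tuples therefore have the same image as soon as
\[
\theta N>\delta\Bigl(\frac t\Lambda\log\Omega+\log(5\|\Gamma_k\|)\Bigr).
\]
The right-hand side is at most $c_5N\eta/\Lambda$, with $c_5$ independent of $k$
and $\Lambda$. So we may take $\theta=2c_5\eta/\Lambda$ once
$\Lambda\geq2c_5$. In the difference of the two tuples we have $P\neq0$, because
$\Gamma_k\neq0$. Moreover $\Gamma_k$ divides $P(\alpha_k,W)$, so
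$P(\alpha_k,f(\alpha_k))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first prove that $\idp_\alpha$ is the ideal of relations of $f(\alpha)$ for
every sufficiently small algebraic $\alpha\neq0$. This statement concerns $f$
alone, so we may replace the system by an iterate $\Phi_j$ and then normalize
it. Take $\ell'=\deg_2\Phi_j+1$ and $\ell=\max(\deg_1\Phi_j,\ell')+1$. As
$j\to\infty$, the resulting $\rho$ and $\rho'$ tend to $\log\lambda/\log d$ and
$\log\mu/\log d$. By~\eqref{condition} we may thus assume that
\[
\chi:=\frac{\rho+\rho\bigl((s+1)\rho+(t-s)\rho'\bigr)}{1+\rho}<1 .
\]

Let $0<|\alpha|<r_0$, and suppose that $f(\alpha)$ satisfies a relation outside
$\idp_\alpha$. The polynomial $P$ of Lemma~\ref{box} is not in $\idp$, as it
involves only $z$ and $W$. With $\eta=d^k$ we have $\ell^k=\eta^\rho$ and
$\ell'^{\,k}=\eta^{\rho'}$. Proposition~\ref{gap} at $\beta=\alpha_k$ gives
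\[
\eta\log\frac1{|\alpha|}\leq\frac{c\,\eta}{\Lambda}+c(\Lambda)\,\eta^{\chi},
\]
where $c$ depends neither on $k$ nor on $\Lambda$, and $c(\Lambda)$ does not
depend on $k$. This is false if we fix a large $\Lambda$ and let $k\to\infty$.
The statement for small points follows. In particular $f(\alpha)$ has
transcendence degree $t$ at such points.

Now return to the original system, and let $\alpha$ be regular and algebraic.
The point $\alpha_k$ is small for large $k$, so Remark~\ref{rem_regular} gives
$\trdeg_\Q\Q(f(\alpha))=t$. The ideal of relations of $f(\alpha)$ is then prime
of dimension $t$ and contains $\idp_\alpha$. By Lemma~\ref{prime}, the two
ideals coincide for all but finitely many $\alpha$.
\end{proof}

\section{Applications}

\subsubsection*{Systems of zero entropy at arbitrary complex points}

\begin{theorem}\label{complex}
Let $f$ satisfy~\eqref{intro_system} with $\lambda=1$. Assume that $R$ is a
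birational transformation of affine $n$-space over $\Qb(z)$, whose Jacobian does
not vanish at $(z,\sigma f)$. Then, for every regular $\alpha\in\C$,
\[
\trdeg_\Q\Q\bigl(\alpha,f_1(\alpha),\dots,f_n(\alpha)\bigr)\geq t .
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{main} we may assume that $\alpha$ is transcendental. Suppose
that the transcendence degree is $r\leq t-1$. By Remark~\ref{rem_regular} we may
take $\alpha$ as small as we wish.

Each iterate of $R$ is birational and \'etale at the solution. By Zariski's main
theorem, its inverse is defined at $(z,f)$. The inverse of a birational
transformation of degree $e$ has degree at most $e^{n-1}$
\cite[Theorem~1.5]{BCW}. Since $\lambda=1$, after iterating and normalizing we
may assume that $R$ and its inverse $R^*$ both have degree at most
$\ell=d^\rho$, with $t\rho<1/3$. For small $\alpha$ we have
$f(\alpha_{k+1})=R^*(\alpha_k,f(\alpha_k))$ for all $k$, with non-zero
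denominators.

The field generated by $\alpha$, $f(\alpha)$ and the coefficients of $R^*$ is
the field of fractions of a ring
$\mathcal O=\Z[\alpha,\xi_2,\dots,\xi_r][\omega]$, where
$\alpha,\xi_2,\dots,\xi_r$ are algebraically independent and $\omega$ is
integral over the ring which they generate. We measure elements of $\mathcal O$
by the degrees and norms of their coordinates in the basis of powers of
$\omega$. Under multiplication, the degrees and $\log\|\cdot\|$ are subadditive
up to a constant.

Write $R^*$ by forms of degree $\ell$ with coefficients in $\mathcal O[z]$, and
put $\eta=d^k$. By induction, using $\ell<d$, the point $(1:f(\alpha_k))$ has
projective coordinates $x_0\neq0,x_1,\dots,x_n$ in $\mathcal O$ with
\[
\deg_\alpha x_i\leq c\eta,\qquad\deg_\xi x_i\leq c\eta^\rho,\qquad
\log\|x_i\|\leq c\eta^\rho .
\]
Let $N=\lceil\eta^{2/3}\rceil$, and let $P\in\Z[z,W]$ have degree $<N$ in each
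variable. The condition $x_0^{tN}P(\alpha_k,f(\alpha_k))=0$ amounts to at most
\[
cN\eta\,(N\eta^\rho)^{r-1}\leq cN^{t-1}\eta^{1+t\rho}=o(N^{t+1})
\]
linear equations in the $N^{t+1}$ coefficients of $P$. The equations have
integer coefficients bounded by $\exp(cN\eta^\rho)$. For large $k$, Siegel's
lemma gives a solution $P\neq0$ with a bound of the same form. As
$(1+(t+1)\rho)/(1+\rho)\leq1+t\rho$, Proposition~\ref{gap} yields
\[
\eta\log\frac1{|\alpha|}\leq cN\eta^\rho+cN^{1+t\rho}=o(\eta),
\]
a contradiction.
\end{proof}

\subsubsection*{Fields closed under linear Mahler equations}

Let $g=R(z,\sigma g)$ be a system as above, possibly empty, with dynamical
degree $\lambda$ and transcendence degree $s$. Let $\mathcal F(g)$ be the
smallest subfield of $\Qb((z))$ which contains $\Qb(z,g)$, is stable under
$\sigma$, and contains every $u\in\Qb((z))$ satisfying a non-trivial equation
\begin{equation}\label{linear}
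a_0u+a_1\sigma u+\dots+a_r\sigma^ru=0,\qquad a_i\in\mathcal F(g).
\end{equation}

\begin{theorem}\label{closure}
The field $\mathcal F(g)$ consists of functions meromorphic in the unit disc and
is stable under differentiation. Assume that $\lambda^{\sqrt{s+1}}<d$, and let
$u=(u_1,\dots,u_p)$ be elements of $\mathcal F(g)$. Then there is a set
$\mathcal E$ without accumulation points in the open unit disc such that
\[
\trdeg_\Q\Q(u(\alpha))=\trdeg_{\Qb(z)}\Qb(z,u)
\]
for every algebraic $\alpha\notin\mathcal E$ with $|\alpha|<1$. If $g$ is empty,
then moreover $\trdeg_\Q\Q(\alpha,u(\alpha))\geq\trdeg_{\Qb(z)}\Qb(z,u)$ for
every complex $\alpha\notin\mathcal E$ with $|\alpha|<1$.
\end{theorem}
\begin{proof}
Call a \emph{tower} a tuple of power series
$f=(\sigma^jg,h^{(1)},\dots,h^{(q)})$ in which $h^{(i)}=M_i\,\sigma h^{(i)}$,
for an invertible matrix $M_i$ over the field generated by $\Qb(z)$ and the
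images under $\sigma$ of the preceding blocks. A tower satisfies a
system~\eqref{system} with $S^{(i)}=M_i(z,X,Y^{(1)},\dots,Y^{(i-1)})\,Y^{(i)}$.
The $i$-th block of the $k$-th iterate is $Y^{(i)}$ multiplied by $k$ matrices,
evaluated at iterates of the preceding blocks. By induction on $i$, its degree
in $Y$ is $O(k^{i-1})$. So $\mu=1$, while $\lambda$ and $s$ are those of $g$.

We claim that $\mathcal F(g)$ is the union $\mathcal F$ of the fields
$\Qb(z,f)$ over all towers. If $f$ is a tower, so is $\sigma f$, and
$\Qb(z,f)\subset\Qb(z,\sigma f)$. Towers with the same first block can be
concatenated. Hence $\mathcal F$ is a field stable under $\sigma$, and
$\mathcal F=\bigoplus_{0\le j<d}z^j\sigma\mathcal F$.

Let $u\neq0$ satisfy~\eqref{linear} over $\mathcal F$, with $r$ minimal. If
$a_0=0$, decomposing the $a_i$ along this direct sum gives an equation of
smaller order. So $a_0a_r\neq0$, and for large $e$ the vector
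$z^e(u,\dots,\sigma^{r-1}u)$ can be appended to a tower. This proves
$\mathcal F(g)\subset\mathcal F$.

Conversely, let $v=M\sigma v$ be a vector of length $r$, with $M$ over
$\mathcal F(g)$. Then $v_i,\dots,\sigma^rv_i$ lie in the span of the $r$
coordinates of $\sigma^rv$, so $v_i\in\mathcal F(g)$. This proves the claim.
Differentiating the system of a tower $f$ shows that the same remark applies to
$v=(1,f')$. So $\mathcal F(g)$ is stable under differentiation. Its elements are
meromorphic by Lemma~\ref{growth}.

Now choose a tower $f$ with $u\subset\Qb(z,f)$, and let $t$ and $t'$ be the
transcendence degrees of $f$ and $u$. The field $\Qb(z,f)$ is algebraic over the
field generated by $z$, $u$ and $t-t'$ coordinates of $f$. Likewise $u$ is
algebraic over the field generated by $z$ and $t'$ of its coordinates. These
dependences specialize at $z=\alpha$, outside the zeros and poles of finitely
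many non-zero meromorphic functions. Let $\mathcal E$ consist of those points
and of the non-regular ones. The equality then follows from Theorem~\ref{main}.
If $g$ is empty, the system of a tower is birational, with Jacobian
$\prod\det M_i\neq0$ and dynamical degree $1$, so Theorem~\ref{complex} gives
the last assertion.
\end{proof}

\subsubsection*{Two examples}

In both examples we check the independence of the functions by radial
asymptotics, an idea used for linear equations in~\cite{BCZ}. We put
$x_k=x_0^{1/d^k}$, with $x_0<1$ close to $1$, so that
$\log\frac1{1-x_k}\asymp k$.

\begin{example}
Define $\varphi_j\in z\Z[[z]]$ by $\varphi_j(z)=z+\varphi_j(z^d)^j$. \emph{If
$d>p^{\sqrt p}$, then $\varphi_1(\alpha),\dots,\varphi_p(\alpha)$ are
algebraically independent for every algebraic $\alpha$ with $0<|\alpha|<1$.}

Take $g=(\varphi_2,\dots,\varphi_p)$ and $h=\varphi_1$. Then $\lambda=p$,
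$\mu=1$ and $s+1\leq p$, so~\eqref{condition} holds. The map $\Phi$ is
polynomial with finite fibres, so every $\alpha$ is regular. Choose $x_0$ with
$\varphi_j(x_0)>1$ for all $j\leq p$. For $j\geq2$ we have
$\varphi_j(x_k)^j\leq\varphi_j(x_{k+1})\leq2\varphi_j(x_k)^j$, whence
$\log\varphi_j(x_k)\asymp j^k$. Also $\varphi_1(x_k)\sim k$. So in any non-zero
polynomial in $1-z,\varphi_1,\dots,\varphi_p$ a single monomial dominates along
the sequence $x_k$, and $t=p$. The case $p=2$, $d=3$ is the example of the
introduction.
\end{example}

\begin{example}
For any $d\geq2$ and $j\geq1$ put
\[
\psi_j(z)=\prod_{k\geq0}\bigl(1-z^{d^k}\bigr)^{-\binom{k+j-1}{j-1}} .
\]
These functions satisfy $(1-z)\psi_j=\sigma\psi_1\cdots\sigma\psi_j$, so they
form a tower in which every point is regular. Since
$\log\psi_j(x_k)\asymp k^{j+1}$, they are algebraically independent over
$\C(z)$. By Theorem~\ref{complex}, \emph{for every complex $\alpha$ with
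$0<|\alpha|<1$ and every $p$, at least $p$ of the numbers
$\alpha,\psi_1(\alpha),\dots,\psi_p(\alpha)$ are algebraically independent.}
\end{example}

\end{document}
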